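\documentclass[twoside,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[left=2.5cm,right=2.5cm,top=2.5cm,bottom=2.5cm]{geometry}
\usepackage[colorlinks]{hyperref}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{\sc Remark}
\newtheorem{example}[lemma]{\sc Example}
\newtheorem{notation}[lemma]{\sc Notation}

\newcommand{\kk}{\Bbbk}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Ss}{\mathbb{S}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\Sp}{\mathcal{S}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\gr}{\mathbf{gr}}
\newcommand{\hq}{/\!\!/}
\newcommand{\loc}{\mathrm{loc}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
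\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\sh}{sh}
\DeclareMathOperator{\cro}{cr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\coker}{coker}

\title[Stable cohomology with coefficients in Hopf algebras]{Stable cohomology of automorphism groups of free groups with coefficients in Hopf algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We compute the stable cohomology of $\Aut(F_n)$ with coefficients in the ring of regular functions on $\Hom(F_n,K)$, where $K$ is a connected affine algebraic group in characteristic zero, or a reductive group in any characteristic. These coefficients are not polynomial functors. In a linear range, the answer is the cohomology of the wreath product $K\wr\Ss_n$. For $K$ trivial, this is the theorem of Galatius. For $K$ reductive, we deduce that the non-constant functions contribute nothing, even over the integers, and that in characteristic zero the same holds for the action of $\Out(F_n)$ on character varieties.
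\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

Automorphism groups of free groups have the same stable homology as symmetric groups, by a theorem of Galatius \cite{Gal11}. With twisted coefficients, their stable cohomology is approached through the category of functors on finitely generated free groups. After the vanishing theorem of \cite{DV15}, Djament \cite{Dja19} expressed stable cohomology with polynomial coefficients in terms of $\Ext$-groups in this category. For tensor powers and exterior powers of the abelianization, these groups were computed by Vespa \cite{Ves18}, and Randal-Williams \cite{RW18} obtained the stable cohomology by topological means. Emprin, Hunter, Livernet, Vespa and Zakharevich \cite{EHLVZ24} described the Yoneda products and derived from them a prop on partitions. The theory also covers bivariant coefficients \cite{KV23,Lin22} and Jacobi diagrams \cite{Kat26}. In all these works the coefficients are polynomial functors, or are assembled from them.

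Taken together, the exterior powers form the functor $F_n\mapsto A^{\otimes n}$ attached to the exterior Hopf algebra $A$ on one generator. Every commutative Hopf algebra defines a functor in this way, see \cite{PV18} and, for the dual construction, \cite{CK16}. If $A=\OO(K)$ is the coordinate ring of an algebraic group, then $A^{\otimes n}$ is the ring of functions on the representation variety $\Hom(F_n,K)=K^n$. For $K=\mathbb G_m$ or $\mathrm{SL}_2$, this functor is not polynomial, and its polynomial quotients have a different stable cohomology (Remark \ref{R:quot}). The closest results known to us concern low degrees. They are Gelander's ergodicity theorem for compact groups \cite{Gel08} and, for mapping class groups, a computation of $H^1$ by Andersen and Villemoes \cite{AV09}.

Our main result, Theorem \ref{T:main}, determines the stable cohomology in all degrees. Let $K$ be a connected affine algebraic group over a field $\kk$, and assume that $K$ is reductive or that $\kk$ has characteristic zero. Then
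\[H^i\big(\Aut(F_n);\OO(K^n)\big)\cong H^i(K\wr\Ss_n;\kk)\]
as soon as $n$ exceeds an explicit linear function of $i$. The right-hand side is the cohomology of the algebraic group $K^n\rtimes\Ss_n$. For reductive groups the range is $n\geqslant 6i+5$, whatever the dimension of $K$. We deduce in Corollary \ref{C:red} that the constants induce an isomorphism
\[H^i(\Aut(F_n);\Z)\cong H^i\big(\Aut(F_n);\OO(K^n)\big)\]
for every split reductive group over $\Z$. Corollary \ref{C:char} is the corresponding vanishing theorem for character varieties, and Corollary \ref{C:zero} gives a closed formula in characteristic zero. We do not claim that the ranges are optimal.

The proof has three parts. In Section \ref{1}, we consider free groups mapping to a fixed free group $G$. We show that their stable homology, suitably localized, is a polynomial functor of $G$. This combines Quillen's rank filtration \cite{Qui73}, Hatcher's sphere complexes, and a vanishing lemma modelled on \cite{DV15}. In Section \ref{2}, we show that our coefficients do not see this localization. The strategy is the one of \cite{Dja19}, where spaces of the same kind are analysed. It rests there on a criterion of Scorichenko, which requires polynomial coefficients; our main new point is that an ergodicity condition can take the place of polynomiality. Galatius' theorem enters through its extension in \cite{RW18}. In Section \ref{3}, the same condition yields stability, by an argument adapted from Ellenberg, Venkatesh and Westerland \cite{EVW16}. Section \ref{4} contains the applications, and ends by returning to exterior powers and partitions, over the integers.

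\bigskip
\noindent\textbf{Notation.}
\begin{enumerate}
\item We fix a commutative ring $\kk$, which is a field whenever a group scheme $K$ appears, except in Corollary \ref{C:red}. Homology has coefficients in $\kk$ by default. Homotopy orbits are written $E\hq\Gamma$.
\item The category of finitely generated free groups is $\gr$, and $\F$ is the category of functors from $\gr$ to $\kk$-modules. The functor $P_n(G)=\kk[\Hom(F_n,G)]$ is projective, and $\Hom_\F(P_n,T)=T(F_n)$. We write $P_1=\kk\oplus\bar P$.
\item We set $\sh T=T(-\ast\Z)=T\oplus\Delta T$. The functor $\sh$ is right adjoint to $P_1\otimes-$ and both are exact, so that
\begin{equation}\label{E:adj}
\Ext^\bullet(P_r\otimes N,T)\cong\Ext^\bullet(N,\sh^rT),\qquad \Ext^\bullet(\bar P\otimes N,T)\cong\Ext^\bullet(N,\Delta T).
\end{equation}
\item A functor $T$ is \emph{polynomial of degree $\leqslant d$} if $\Delta^{d+1}T=0$, or equivalently if its cross-effect $\cro_{d+1}T$ vanishes. This property is preserved by subquotients, extensions and colimits. Degrees add up under tensor products.
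\item For an affine group scheme $K$, we denote by $\OO_K\in\F$ the functor $G\mapsto\OO(\Hom(G,K))$. Thus $\OO_K(F_n)=\OO(K^n)$. Algebraic groups are smooth, and reductive groups are connected.
\item For a simplicial complex $S$, we denote by $\hat C(S)$ its augmented chain complex, graded so that a simplex with $j\geqslant0$ vertices has degree $j$.
\end{enumerate}

\section{A polynomial functor built from free groups over a free group}\label{1}

This section attaches to $G\in\gr$ a sequence of stable homology groups $h_i(G)$, and proves that they depend polynomially on $G$.

\subsection{Two stabilizations}

\begin{definition}
For $G\in\gr$, we set
\[\B_n(G)=\Hom(F_n,G)\hq\Aut(F_n),\qquad \B(G)=\coprod_{n\geqslant0}\B_n(G).\]
The free product makes $\B(G)$ a symmetric monoidal groupoid. Hence $R(G)=H_0(\B(G))$ is a commutative ring, graded by $n$. An element $g\in G$ defines a class $\delta_g\in R(G)_1$, and we write $\sigma=\delta_1$.
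\end{definition}

By Nielsen's theorem, two morphisms $F_n\to G$ lie in the same orbit if and only if they have the same image. For a graded $R(G)$-module $M$, let $M^\sigma$ be the colimit of the maps $\sigma:M_n\to M_{n+1}$. The operators $e_g=\delta_g/\sigma$ on $M^\sigma$ then have the following property:
\begin{equation}\label{E:e}
\text{$e_1=\mathrm{id}$, and $e_{g_1}\cdots e_{g_r}$ depends only on the subgroup $\langle g_1,\dots,g_r\rangle$.}
\end{equation}
In particular they are commuting idempotents. Let $e_G$ be their product over a basis of $G$, and set
\[M^\loc=M^\sigma\Big/\sum_{g\in G}(1-e_g)M^\sigma\cong e_GM^\sigma .\]
The first description shows that this construction is natural in $G$, and the second that it is exact.

\begin{notation}
We write $h_i^\sigma(G)=H_i(\B(G))^\sigma$ and $h_i(G)=H_i(\B(G))^\loc$. These are objects of $\F$, and $h_0=\kk$.
\end{notation}

\begin{theorem}\label{T:poly}
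The functor $h_i$ is polynomial of degree $\leqslant i$.
\end{theorem}

The proof takes up the rest of the section. Each construction in it is natural in $G$ and commutes with taking the free product with a fixed morphism $F_j\to G$. The resulting spectral sequences are therefore $R(G)$-linear, and we may apply $(-)^\loc$ to them.

\subsection{Adding legs}

Let $f:F_n\to G$ be surjective. Let $\Gamma\subset\Aut(F_n)$ be its stabilizer, $N$ its kernel, and $L=H_1(N)$. Since $N$ is a free group, $L$ is a free $\kk$-module. Let $\Gamma'$ and $L'$ be the same objects for the extension of $f$ to $F_n\ast\langle y\rangle$ sending $y$ to $1$. We still denote by $\sigma$ the map $H_i(\Gamma;L^{\otimes t})\to H_i(\Gamma';L'^{\otimes t})$.

\begin{lemma}\label{L:nil}
For all $t\geqslant1$, the iterate $\sigma^{i+1}$ vanishes on $H_i(\Gamma;L^{\otimes t})$.
\end{lemma}

\begin{proof}
Let $u\in N$ act by $y\mapsto yu$, fixing $F_n$. This defines a morphism $N\rtimes\Gamma\to\Gamma'$. The submodule $E=(L\oplus\kk[y])\otimes L^{\otimes(t-1)}$ of $L'^{\otimes t}$ is stable under $N\rtimes\Gamma$, and fits in an exact sequence
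\[0\to L^{\otimes t}\to E\to L^{\otimes(t-1)}\to0 .\]
The group $N$ acts trivially on both ends. As $u$ sends $[y]$ to $[y]+[u]$, the connecting map $H_1(N;L^{\otimes(t-1)})\to H_0(N;L^{\otimes t})$ is an isomorphism. Hence $H_0(N;E)=L^{\otimes(t-1)}$ and $H_1(N;E)=L^{\otimes(t+1)}$, and the higher groups vanish. The Hochschild--Serre spectral sequence gives an exact sequence
\[H_{i-1}(\Gamma;L^{\otimes(t+1)})\to H_i(N\rtimes\Gamma;E)\to H_i(\Gamma;L^{\otimes(t-1)}).\]
The map $\sigma$ factors through the middle term, where the image of $H_i(\Gamma;L^{\otimes t})$ maps to zero on the right. So the image of $\sigma$ is contained in that of the composite
\[\beta:H_{i-1}(\Gamma;L^{\otimes(t+1)})\to H_i(N\rtimes\Gamma;E)\to H_i(\Gamma';L'^{\otimes t}).\]
The maps $\sigma\beta$ and $\beta\sigma$ differ by the exchange of the two new generators. This exchange lies in the stabilizer, so it acts trivially on homology and $\sigma\beta=\beta\sigma$. The lemma follows by induction on $i$.
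\end{proof}

For a finite set $I$, we put
\[\B^I_n(G)=\big(\Hom(F_n,G)\times G^I\big)\hq\big(F_n^I\rtimes\Aut(F_n)\big),\qquad \B^I(G)=\coprod_n\B_n^I(G),\]
where $(u_a)\in F_n^I$ sends $(f,(g_a))$ to $(f,(f(u_a)g_a))$. The projection $\B^I(G)\to\B(G)$ has a section, given by $g_a=1$.

\begin{lemma}\label{L:legs}
The projection induces an isomorphism $H_\ast(\B^I(G))^\loc\cong h_\ast(G)$.
\end{lemma}

\begin{proof}
Multiplication by the class of $\mathrm{id}_G$ lands in the components where $f$ is surjective, so we may restrict to these. There, the projection is $B(N^I\rtimes\Gamma)\to B\Gamma$, and $H_t(N^I)$ is a sum of copies of $L^{\otimes t}$. In each degree, the kernel of the projection thus has a finite filtration by subquotients of sums of groups $H_i(\Gamma;L^{\otimes t})$ with $t\geqslant1$. By Lemma \ref{L:nil}, it is killed by a power of $\sigma$.
\end{proof}

\subsection{Recollections on sphere complexes}

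Let $M_{g,b}$ be the connected sum of $g$ copies of $S^1\times S^2$, with $b$ open balls removed. Its \emph{sphere complex} has as simplices the isotopy classes of systems of disjoint spheres, which are pairwise non-isotopic and neither bound a ball nor are parallel to the boundary. The link of a system is the join of the sphere complexes of the complementary pieces.

We denote by $\Sp_n$ the sphere complex of $M_{n,1}$. Choosing a base point on the boundary, we identify the fundamental group with $F_n$, and $\Aut(F_n)$ acts on $\Sp_n$. For a system $s$, the piece containing the base point is called \emph{inner} and the others are called \emph{outer}. The fundamental group $D(s)$ of the inner piece is a free factor of $F_n$, which is proper if $s\neq\emptyset$. Let $I(s)$ be the set of boundary spheres of the inner piece, other than $\partial M_{n,1}$.

We call $s$ \emph{star-shaped} if all its spheres touch the inner piece and all its outer pieces are simply connected. In that case $I=I(s)$ is partitioned into blocks. There is a block of size two for each sphere touching the inner piece on both sides, and a block of size at least three for each outer piece. The isomorphism class of this partitioned set is the \emph{type} of $s$. We denote by $c$ the number of blocks and by $W$ the finite group of permutations of $I$ preserving the partition. We use three known facts.

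\begin{enumerate}
\item[(S1)] The sphere complex of $M_{g,b}$ is contractible for $g\geqslant1$ \cite[Theorem 2.1]{Hat95}. For $g=0$, a sphere is determined by the partition it induces on the boundary components.
\item[(S2)] For a non-trivial proper free factor $D$ of $F_n$, the systems $s\in\Sp_n$ with $D(s)\supseteq D$ form a contractible subcomplex \cite[Section 2]{HV98}.
\item[(S3)] The star-shaped systems of a given type form a single orbit. The stabilizer of $s$ is $(D^I\rtimes\Aut(D))\rtimes W$, where $D=D(s)$. This is the usual description of the automorphisms of a graph of groups with trivial edge groups, see \cite{HV04,Lev05}.
\end{enumerate}

For $s$ star-shaped, van Kampen's theorem identifies $\Hom(F_n,G)$ with $(\Hom(D,G)\times G^I)/G^c$. Here each factor of $G^c$ acts freely, by right translation on the coordinates of one block. Together with (S3), this gives
\begin{equation}\label{E:stab}
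\Hom(F_n,G)\hq\mathrm{Stab}(s)\simeq\B^I_{\rk D}(G)\hq(G^c\rtimes W).
\end{equation}

\subsection{The rank filtration}

For $n>m\geqslant1$, let $\Sp_n^m\subset\Sp_n$ consist of the systems with $\rk D(s)\geqslant n-m$. Set
\[Y^m_j(G)=\Big(\bigoplus_{n>m}H_j\big(\Aut(F_n);\hat C(\Sp^m_n)\otimes P_n(G)\big)\Big)^\loc ,\]
where $R(G)$ acts by adding summands $S^1\times S^2$ to the inner piece.

\begin{lemma}\label{L:Y}
Let $q\geqslant1$, and assume that $h_j$ has degree $\leqslant j$ for all $j<q$. Then $Y^m_{q+1}$ has degree $\leqslant q$ for all $m\geqslant1$.
\end{lemma}

\begin{proof}
Put $w(s)=3(n-\rk D(s))-|I(s)|$. Removing a sphere which does not touch the inner piece leaves $w$ unchanged. Removing a sphere which touches it on both sides lowers $w$ by $1$. Removing a sphere between the inner piece and an outer piece $M_{g,b}$ lowers $w$ by $3g+b-2\geqslant1$. So $w$ defines a filtration of $\hat C(\Sp_n^m)$ by subcomplexes, of length at most $3m$. The subcomplex $w\leqslant1$ is spanned by the empty system and the non-separating spheres.

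The associated graded complex is a direct sum over the systems $s$ all of whose spheres touch the inner piece. The summand $C_s$ is the complex $\hat C$ of the join of the sphere complexes of the outer pieces, shifted by $|s|$ and twisted by the orientation of $s$. By (S1), it is acyclic unless $s$ is star-shaped. In that case the stabilizer acts on it through $W$, and it is a complex of free $\kk$-modules in degrees $\geqslant|s|$.

Fix a star-shaped type. By Shapiro's lemma, (\ref{E:stab}) and Lemma \ref{L:legs}, its contribution after localization is
\[H_\ast\big(\B(G)\times B(G^c\rtimes W);C_s\big)^\loc .\]
This is computed by spectral sequences from the groups
\begin{equation}\label{E:terms}
H_u\big(W;\,h_j(G)\otimes H_v(G^c)\otimes(C_s)_t\big),
\end{equation}
in total degree $u+j+v+t$. The functor $H_v(G^c)$ is a sum of copies of the $v$-th tensor power of the abelianization. So, if $j<q$, the functor (\ref{E:terms}) has degree $\leqslant j+v$.

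If $s$ is star-shaped and $w(s)\geqslant2$, then $|s|\geqslant2$. In total degree $q+1$ we then have $j+v\leqslant q-1$. Thus the quotient by the subcomplex $w\leqslant1$ contributes a functor of degree $\leqslant q-1$.

The subcomplex $w\leqslant1$ contributes the homology of the cone of a map which, after localization, reads
\[H_\ast\big(\B(G)\times BG\times B\Ss_2\big)^\loc\longrightarrow h_\ast(G).\]
Its restriction to $\B(G)\times\mathrm{pt}$ is multiplication by $\sigma$, which is invertible. Hence the homology of the cone in degree $q+1$ is $H_q(\B(G)\times BG\times B\Ss_2,\B(G)\times\mathrm{pt})^\loc$. This only involves terms with $j<q$ and $j+v\leqslant q$, so it has degree $\leqslant q$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:poly}]
We argue by induction, and consider $h_q$ for $q\geqslant1$. For $\ell\geqslant1$, let $\V_\ell$ be the category of morphisms $f:F_n\to G$ with $n\geqslant\ell$, whose arrows are the injections onto a free factor that commute with the maps to $G$. Let $z$ be the trivial morphism $F_\ell\to G$. The natural transformations $f\to f\ast z\leftarrow z$ show that $\V_\ell$ is contractible.

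Filter $\V_\ell$ by the full subcategories $\V_\ell^m$ of objects with $n\leqslant\ell+m$, so that $\V_\ell^0=\B_\ell(G)$. The free product makes $\B(G)$ act on $\V=\coprod_\ell\V_\ell$, preserving the filtration by $m$. Since $H_q(\V)=0$, the functor $h_q$ is a quotient of $H_{q+1}(\V,\V^0)^\loc$. It therefore suffices to show that $H_{q+1}(\V^m,\V^{m-1})^\loc$ has degree $\leqslant q$ for every $m\geqslant1$.

Let $n=\ell+m$. The category of objects of $\V_\ell^{m-1}$ over a given $f:F_n\to G$ is equivalent to the poset $\mathcal P$ of proper free factors of $F_n$ of rank $\geqslant\ell$. As in \cite{Qui73}, we obtain
\[H_\ast(\V^m_\ell,\V_\ell^{m-1})\cong H_\ast\big(\Aut(F_n);\hat C(\mathcal P)\otimes P_n(G)\big).\]
The equivariant map $s\mapsto D(s)$, from the poset of simplices of $\Sp_n^m$ to $\mathcal P^{\mathrm{op}}$, is a homotopy equivalence by (S2) and Quillen's fibre lemma. Hence $H_{q+1}(\V^m,\V^{m-1})^\loc=Y^m_{q+1}$, and Lemma \ref{L:Y} applies.
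\end{proof}

\section{On negligible functors}\label{2}

Stable cohomology is controlled by the functors $h_i^\sigma$, which are much larger than the $h_i$. We show here that the difference is invisible to the coefficients we have in view, and we then identify $h_i$.

\subsection{A vanishing criterion}

\begin{definition}
A functor $N\in\F$ is \emph{negligible} if it admits operators $e_g$ on $N(G)$, natural in the pair $(G,g)$, which satisfy (\ref{E:e}) and such that $e_G=0$ for every $G$.
\end{definition}

The kernel $N_i$ of the surjection $h_i^\sigma\to h_i$ is negligible. For any negligible $N$, consider
\[\mu:\bar P\otimes N\to N,\qquad([g]-[1])\otimes x\mapsto(e_g-1)x .\]
The operator $1=1-e_G$ lies in the ideal generated by the $1-e_g$, so $\mu$ is surjective. Its kernel is negligible, for the operators $1\otimes e_g$. We thus have an exact sequence
\begin{equation}\label{E:res}
0\to N'\to\bar P\otimes N\xrightarrow{\ \mu\ }N\to0,\qquad N'\text{ negligible}.
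\end{equation}

\begin{definition}
Let $r\geqslant1$. An affine group scheme $K$ over a field $\kk$ is \emph{$r$-ergodic} if the only $\Aut(F_r)$-invariant elements of $\OO(K^r)$ are the constants.
\end{definition}

\begin{proposition}\label{P:neg}
Let $T$ be a polynomial functor, or the functor $\OO_K$ for an $r$-ergodic group $K$. Then $\Ext^\bullet(N,T)=0$ for every negligible $N$.
\end{proposition}

\begin{proof}
It is enough to show that $\mu^\ast$ vanishes on $\Ext^\bullet(N,T)$ for all negligible $N$. Indeed, (\ref{E:res}) then shows that $\Ext^{i-1}(N',T)\to\Ext^i(N,T)$ is surjective, and we conclude by induction on $i$.

If $T$ is polynomial, the target of $\mu^\ast$ is $\Ext^\bullet(N,\Delta T)$ by (\ref{E:adj}). It vanishes by induction on the degree of $T$. This case is Scorichenko's argument.

Now let $T=\OO_K$ and $A=\OO(K)$. By (\ref{E:e}), the map
\[\mu_r:P_r\otimes N\to N,\qquad[g_1,\dots,g_r]\otimes x\mapsto e_{g_1}\cdots e_{g_r}x\]
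is invariant under the action of $\Aut(F_r)$ on $P_r$. Let $E$ be the additive functor $V\mapsto\Ext^i(N,T\otimes V)$ on vector spaces. As $\sh^rT=T\otimes A^{\otimes r}$, formula (\ref{E:adj}) gives
\[\Ext^i(P_r\otimes N,T)\cong E(A^{\otimes r}),\]
and the image of $\mu_r^\ast$ consists of invariant elements. Choose generators $\gamma_1,\dots,\gamma_p$ of $\Aut(F_r)$. By ergodicity, the sequence of vector spaces
\[0\to\kk\to A^{\otimes r}\xrightarrow{(\gamma_j-1)_j}(A^{\otimes r})^{\oplus p}\]
is exact, and it remains exact after applying $E$, since we work over a field. So every class $\mu_r^\ast\xi$ comes from $E(\kk)$. In other words, it is pulled back along the augmentation $P_r\otimes N\to N$.

Let $\bar P\to P_r$ send $[g]-[1]$ to $[g,1,\dots,1]-[1,\dots,1]$. The restriction of the augmentation along this map is zero, and that of $\mu_r$ is $\mu$. Hence $\mu^\ast\xi=0$.
\end{proof}

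\begin{lemma}\label{L:simp}
Let $G_\bullet$ be a simplicial object of $\gr$ with $G_0$ trivial. Then $\pi_\ast N(G_\bullet)=0$ for every negligible $N$.
\end{lemma}

\begin{proof}
Assume the result in degrees $<i$, for all negligible functors. The simplicial module $\bar P(G_\bullet)$ is levelwise free and vanishes in degree $0$. By the Eilenberg--Zilber theorem, $\pi_i(\bar P\otimes N)(G_\bullet)=0$. Then (\ref{E:res}) embeds $\pi_iN(G_\bullet)$ in $\pi_{i-1}N'(G_\bullet)=0$.
\end{proof}

\subsection{Comparison with wreath products}

For a connected pointed space $X$, set $\mathcal G_n(X)=\mathrm{Map}_\ast(BF_n,X)\hq\Aut(F_n)$. Then $\mathcal G_n(BG)$ is naturally equivalent to $\B_n(G)$. Write $Q=\Omega^\infty\Sigma^\infty$. The Becker--Gottlieb transfer of the universal family of graphs, followed by evaluation, gives a map
\[\tau_n:\mathcal G_n(X)\to Q_{1-n}(X_+)\simeq Q_0(X_+).\]
We rely on the following extension of Galatius' theorem.

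\begin{theorem}[{\cite[Theorem 4.1]{RW18}}]\label{T:RW}
If $X$ is simply connected, then $\tau_n$ induces an isomorphism on integral homology in degrees $\leqslant(n-3)/2$.
\end{theorem}

The transfer is constructed on the family of graphs before mapping to $X$. So $\tau_n$ is natural in $X$, and so are the homotopies expressing its additivity under wedge sums of graphs.

Let $\Phi(G)$ be the mapping telescope of the complexes $C_\ast(\B_n(G))$ along $\sigma$, so that $H_i\Phi=h_i^\sigma$. Let $\Psi(G)=C_\ast(Q_0(BG_+))$. The maps $\tau_n$ define a morphism
\[\tau:\Phi\to\Psi\]
in the derived category of $\F$. By additivity, and because $Q_0(BG_+)$ is connected, we have $\tau_\ast e_g=\tau_\ast$. Hence $\tau_\ast$ factors through a map $\bar\tau_i:h_i\to H_i\Psi$.

By the Barratt--Priddy--Quillen--Segal theorem \cite{Seg74}, the complex $\Psi(G)$ is naturally quasi-isomorphic to $C_\ast(G\wr\Ss_\infty)$. In particular $H_i\Psi$ is polynomial of degree $\leqslant i$.

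\begin{proposition}\label{P:iso}
The map $\bar\tau_i$ is an isomorphism for all $i$.
\end{proposition}

\begin{proof}
Let $Z$ be the cone of $\tau$. The functor $H_jZ$ has a filtration with successive quotients $\coker\bar\tau_j$, $N_{j-1}$ and $\ker\bar\tau_{j-1}$. The first and the last are polynomial, by Theorem \ref{T:poly}. Suppose that $U=\coker\bar\tau_q\oplus\ker\bar\tau_{q-1}$ is non-zero, with $q$ minimal, and let $d$ be its exact degree.

Let $\Gamma_\bullet$ be Milnor's free simplicial group on the simplicial circle. Then $\Gamma_0$ is trivial and $|B\Gamma_\bullet|\simeq S^2$. Let $G_\bullet$ be the free product of $d$ copies of $\Gamma_\bullet$, and let $X=|BG_\bullet|$, a wedge of $2$-spheres. We have $|G_\bullet|\simeq\Omega X$, and finite products and homotopy orbits commute with realization. Therefore $\Phi(G_\bullet)$ computes the colimit of the $H_\ast(\mathcal G_n(X))$, and $\Psi(G_\bullet)$ computes $H_\ast(Q_0(X_+))$. By Theorem \ref{T:RW}, the total complex $Z(G_\bullet)$ is acyclic. So is its direct summand $\cro_dZ(\Gamma_\bullet,\dots,\Gamma_\bullet)$.

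For $T\in\F$, write $\Pi_p(T)=\pi_p\cro_dT(\Gamma_\bullet,\dots,\Gamma_\bullet)$. We have just obtained a spectral sequence
\[E^2_{p,j}=\Pi_p(H_jZ)\Longrightarrow0 .\]
The functors $\Pi_p$ have three properties.
\begin{itemize}
\item We have $\Pi_p=0$ for $p<d$. Indeed, we are taking the diagonal of a $d$-fold simplicial module which vanishes as soon as one index is $0$.
\item We have $\Pi_\ast(N)=0$ for $N$ negligible, by Lemma \ref{L:simp}.
\item If $T$ has degree $\leqslant d$, then $\cro_dT$ is additive in each variable, so it is the tensor product of $\cro_dT(\Z,\dots,\Z)$ with the $d$ abelianizations. Hence $\Pi_\ast(T)$ is $\cro_dT(\Z,\dots,\Z)$, concentrated in degree $d$.
\end{itemize}
It follows that $E^2_{p,j}=0$ if $p<d$ or $j<q$, and that $E^2_{d,q}\neq0$ because $\cro_dU(\Z,\dots,\Z)\neq0$. This corner term survives, which is a contradiction.
\end{proof}

\begin{theorem}\label{T:comp}
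Let $T$ be as in Proposition \ref{P:neg}. Assume that the stabilization maps
\[H^j(\Aut(F_{n+1});T(F_{n+1}))\to H^j(\Aut(F_n);T(F_n))\]
are bijective for $j\leqslant i$ and $n\geqslant n_0$. Then, for $n\geqslant n_0$ and $m\geqslant2i+2$, there is an isomorphism, natural in $T$,
\[H^i(\Aut(F_n);T(F_n))\cong H^i\big(\Hom_\F(C_\ast(-\wr\Ss_m),T)\big),\]
where $C_\ast$ denotes the bar complex.
\end{theorem}

\begin{proof}
The complex $C_\ast(\B_n)$ consists of sums of copies of $P_n$. By Yoneda's lemma,
\[\Hom_\F(C_\ast(\B_n),T)=C^\ast(\Aut(F_n);T(F_n)).\]
The Milnor exact sequence and the hypothesis identify the left-hand side of the statement with the hyper-$\Ext$ group $\Ext^i(\Phi,T)$. By Proposition \ref{P:iso}, the cone of $\tau$ is bounded below and has negligible homology. Hence $\Ext^i(\Phi,T)\cong\Ext^i(\Psi,T)$, by Proposition \ref{P:neg}.

Finally, $H_j(G\wr\Ss_m)\to H_j(G\wr\Ss_{m+1})$ is surjective for $m\geqslant2j$ and bijective for $m>2j$ \cite[Proposition 1.6]{HW10}. So we may replace $\Psi$ by $C_\ast(-\wr\Ss_m)$. This is a complex of projective functors, since its term of degree $p$ is a sum of copies of $P_{mp}$.
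\end{proof}

\section{A stability theorem for Hopf algebras}\label{3}

In this section $\kk$ is a field. We first exhibit ergodic groups, and then prove that ergodicity implies the stability hypothesis of Theorem \ref{T:comp}.

\subsection{Ergodic groups}

\begin{proposition}\label{P:erg}
A reductive group is $3$-ergodic. In characteristic zero, a connected affine algebraic group $K$ is $(\dim K+1)$-ergodic.
\end{proposition}

\begin{proof}
Invariants commute with field extensions, so we may assume that $\kk$ is algebraically closed and uncountable.

We claim that a connected group $K$ is $r$-ergodic if some $r-1$ elements generate a Zariski dense subgroup. Let $\phi\in\OO(K^r)$ be invariant. It lies in $\OO(K^{r-1})\otimes V$, for a finite-dimensional subspace $V\subset\OO(K)$ stable under right translations. Consider the tuples $(g_1,\dots,g_{r-1})$ whose common fixed vectors in $V$ are all constant. They form an open subset of $K^{r-1}$, which is non-empty by hypothesis, hence dense. The automorphisms $x_r\mapsto x_rx_j$ show that $\phi(g_1,\dots,g_{r-1},-)$ is such a fixed vector. So $\phi$ does not depend on its last variable. By symmetry it is constant, which proves the claim.

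Let $K$ be reductive. A maximal torus $S$ is the closure of a cyclic subgroup $\langle t\rangle$. Only finitely many closed subgroups $H$ contain $S$. Indeed, $H^\circ$ is generated by $S$ and root subgroups \cite[13.20]{Bor91}, and $H=H^\circ N_H(S)$. If $g$ lies outside the proper ones, then $\langle t,g\rangle$ is dense.

In characteristic zero, a connected group is generated by its tori and its one-dimensional unipotent subgroups. Each of these is the closure of a cyclic subgroup. Adding them one at a time so as to raise the dimension, we see that $\dim K$ of them suffice.
\end{proof}

\subsection{Stability}

Let $K$ be $r$-ergodic, and let $A=\OO(K)$, with counit $\varepsilon$. We fix $q$ and write
\[M^n=H^q(\Aut(F_n);A^{\otimes n}),\]
with $M^n=0$ for $n<0$. The group $\Aut(F_n)$ is of type $FP_\infty$ \cite{CV86}, so its cohomology commutes with direct sums. Restriction to $\Aut(F_{n-j})$ thus defines maps
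\[\rho_j:M^n\to M^{n-j}\otimes A^{\otimes j},\]
which are the iterates of $\rho=\rho_1$. The stabilization map is $s=(1\otimes\varepsilon)\rho$. Since $\Aut(F_j)$ centralizes $\Aut(F_{n-j})$, the map $\rho_j$ takes values in $M^{n-j}\otimes(A^{\otimes j})^{\Aut(F_j)}$.

\begin{definition}
Let $\mathcal K_n(q)$ be the cochain complex with $\mathcal K^p_n(q)=M^{n-p}\otimes A^{\otimes p}$ for $p\geqslant0$. Its differential is $d=\sum_{j=0}^p(-1)^jd^j$, where $d^j$ applies $\rho$ and moves the new factor $A$ past the first $j$ of the old ones.
\end{definition}

\begin{lemma}\label{L:a}
If $s:M^n\to M^{n-1}$ is bijective for all $n>a$, then $H^p(\mathcal K_n(q))=0$ for $n>a+p$.
\end{lemma}

\begin{proof}
Let $\eta:\mathcal K_n^p\to\mathcal K_{n-1}^{p-1}$ apply $\varepsilon$ to the first factor $A$. Then $\eta d^0=s\otimes1$ and $\eta d^j=d^{j-1}\eta$ for $j\geqslant1$. So $\eta d+d\eta=s\otimes1$, and $s\otimes1:\mathcal K_n\to\mathcal K_{n-1}$ is a null-homotopic chain map. For $n>a+p$, it is bijective in degrees $p-1$ and $p$, hence injective on $H^p$.
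\end{proof}

\begin{lemma}\label{L:b}
Let $b\geqslant0$. If $H^0(\mathcal K_n(q))=H^1(\mathcal K_n(q))=0$ for all $n>b$, then $s:M^n\to M^{n-1}$ is bijective for $n>b+r$.
\end{lemma}

\begin{proof}
The hypothesis says that, for $n>b$, the map $\rho$ identifies $M^n$ with the space of those $z\in M^{n-1}\otimes A$ such that $(\rho\otimes1)z$ is symmetric in the two factors $A$.

Let $n\geqslant b+r$ and $x\in M^n$. By ergodicity, $\rho_rx=s^rx\otimes1^{\otimes r}$. Applying $\varepsilon$ to the last factor gives $\rho_{r-1}(sx)=s^rx\otimes1^{\otimes(r-1)}$. Therefore $\rho_{r-1}\otimes1$ kills $\rho x-sx\otimes1$. But $\rho_{r-1}$ is injective on $M^{n-1}$, because $n-r+1>b$. We obtain
\[\rho x=sx\otimes1\qquad\text{for }x\in M^n,\ n\geqslant b+r,\]
so $s$ is injective in this range. If $n>b+r$ and $y\in M^{n-1}$, then $(\rho\otimes1)(y\otimes1)=sy\otimes1\otimes1$ is symmetric. Hence $y\otimes1=\rho x$ for some $x\in M^n$, and $sx=y$.
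\end{proof}

\begin{proposition}\label{P:stab}
The map $s:H^q(\Aut(F_n);A^{\otimes n})\to H^q(\Aut(F_{n-1});A^{\otimes(n-1)})$ is bijective for $n>a_q$, where $a_q=(r+3)(q+1)-1$.
\end{proposition}

\begin{proof}
Consider the semi-simplicial set whose $(p-1)$-simplices are the tuples $(D;x_1,\dots,x_p)$ such that $F_n=D\ast\langle x_1\rangle\ast\dots\ast\langle x_p\rangle$, with all $x_j\neq1$. A face map absorbs one of the $x_j$ into $D$. This semi-simplicial set is $\frac{n-3}2$-connected \cite[Section 5.2]{RWW17}.

The group $\Aut(F_n)$ acts transitively on the $(p-1)$-simplices, with stabilizer $\Aut(F_{n-p})$. The spectral sequence of the augmented action, with coefficients in $A^{\otimes n}$, thus has
\[E_1^{p,q}=\mathcal K_n^p(q),\qquad d_1=d,\qquad E_\infty^{p,q}=0\ \text{ for }p+q\leqslant\tfrac{n-1}2 .\]

We proceed by induction on $q$. Let $b=(r+3)q+2$, and take $n>b$ and $p\in\{0,1\}$. Then $n\geqslant2q+3$, so $E_\infty^{p,q}=0$. No differential $d_j$ with $j\geqslant2$ enters $E^{p,q}$, and the one which leaves it lands in $E^{p+j,q-j+1}$. We have
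\[a_{q-j+1}+p+j\leqslant b-(r+2)(j-2)<n,\]
so this target vanishes, by Lemma \ref{L:a} and the induction hypothesis. Hence $E_2^{0,q}=E_2^{1,q}=0$ for $n>b$. We conclude by Lemma \ref{L:b}, as $b+r=a_q$.
\end{proof}

\begin{theorem}\label{T:main}
Let $K$ be an $r$-ergodic affine group scheme over a field $\kk$. For $n\geqslant(r+3)(i+1)-1$, there is an isomorphism, natural in $K$,
\[H^i\big(\Aut(F_n);\OO(K^n)\big)\cong H^i(K\wr\Ss_n;\kk),\]
where the right-hand side is the Hochschild cohomology of the group scheme $K\wr\Ss_n$. This applies with $r=3$ to every reductive group, and with $r=\dim K+1$ to every connected affine algebraic group in characteristic zero.
\end{theorem}

\begin{proof}
By Proposition \ref{P:stab}, we may apply Theorem \ref{T:comp} to $T=\OO_K$, with $m=n\geqslant2i+2$. By Yoneda's lemma,
\[\Hom_\F\big(\kk[(-\wr\Ss_n)^p],\OO_K\big)=\OO\big((K\wr\Ss_n)^p\big).\]
The faces of the bar complex are given by the group law of the wreath product, so they induce the cofaces of the Hochschild complex. The last sentence is Proposition \ref{P:erg}.
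\end{proof}

\begin{remark}
The hypothesis cannot be dropped. If $K$ is a non-trivial finite group, the characteristic function of the trivial morphism is a non-constant invariant for every $n\geqslant1$. If $K=\mathbb G_a$ in characteristic $p$, so are the Dickson invariants. In both cases the conclusion already fails for $i=0$.
\end{remark}

\section{Relation with character varieties and partitions}\label{4}

We now make Theorem \ref{T:main} explicit, starting with reductive groups.

\begin{corollary}\label{C:red}
Let $\kk$ be a field and $K$ a reductive group over $\kk$, or let $\kk=\Z$ and $K$ a split reductive group scheme over $\Z$. For $n\geqslant6i+5$, the inclusion of the constants induces an isomorphism
\[H^i(\Aut(F_n);\kk)\xrightarrow{\ \cong\ }H^i\big(\Aut(F_n);\OO(K^n)\big).\]
\end{corollary}

\begin{proof}
Over a field, Kempf's vanishing theorem gives $H^j(K^n;\kk)=0$ for $j>0$ \cite[II.4]{Jan03}. Hence $H^\ast(K\wr\Ss_n;\kk)=H^\ast(\Ss_n;\kk)$, and we apply Theorem \ref{T:main} to the morphism $K\to1$.

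Over $\Z$, write $\OO(K^n)=\Z\oplus J$, where $J$ is the augmentation ideal, a torsion-free group. By the case of fields, the cohomology of $J/p$ and of $J\otimes\mathbb Q$ vanishes in degrees $\leqslant i$. The first fact shows that $H^i(\Aut(F_n);J)$ has no $p$-torsion. The second shows that it is a torsion group, since $\Aut(F_n)$ is of type $FP_\infty$. So it is zero.
\end{proof}

The ring $\OO(K^n)^K$ of functions invariant under simultaneous conjugation is the coordinate ring of the character variety of $F_n$. Inner automorphisms act trivially on it.

\begin{corollary}\label{C:char}
Let $K$ be reductive over a field of characteristic zero. For $i\geqslant1$ and $n\geqslant6i+5$, we have
\[H^i\big(\Out(F_n);\OO(K^n)^K\big)=0 .\]
\end{corollary}

\begin{proof}
The Reynolds operator makes $\OO(K^n)^K$ a direct summand of the $\Aut(F_n)$-module $\OO(K^n)$. The latter has no cohomology in degree $i$, by Theorem \ref{T:main}. The fibre $BF_n$ of $B\Aut(F_n)\to B\Out(F_n)$ has Euler characteristic $1-n\neq0$. By the transfer, inflation from $\Out(F_n)$ to $\Aut(F_n)$ is therefore injective.
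\end{proof}

\begin{corollary}\label{C:zero}
Let $K$ be a connected affine algebraic group in characteristic zero. In the range of Theorem \ref{T:main}, the graded vector space $H^\ast(\Aut(F_n);\OO(K^n))$ agrees with the free graded commutative algebra on $H^{>0}(K;\kk)$.
\end{corollary}

\begin{proof}
We have $H^\ast(K\wr\Ss_n;\kk)=(H^\ast(K;\kk)^{\otimes n})^{\Ss_n}$, which has this description in degrees $\leqslant n$.
\end{proof}

\begin{example}
Let $K$ be reductive in characteristic zero, with Lie algebra $\mathfrak k$. Its tangent group $TK=K\ltimes\mathfrak k$ satisfies
\[\OO((TK)^n)=\bigoplus_jS^j\Omega^1(K^n),\qquad H^\ast(TK;\kk)=(\Lambda^\ast\mathfrak k^\vee)^K .\]
The index $j$ is recorded by the scalings of $\mathfrak k$. For $K=\mathrm{SL}_2$, the stable cohomology of $\Aut(F_n)$ with coefficients in all symmetric differentials on $K^n$ is therefore two-dimensional. Besides the constants, there is one class, in $H^3(\Aut(F_n);S^3\Omega^1(K^n))$.
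\end{example}

We end with the exterior powers. Their rational stable cohomology is spanned by partitions \cite{Dja19,Ves18,RW18}, and Theorem \ref{T:comp} shows what becomes of this over the integers.

\begin{example}\label{X:ext}
Take $\kk=\Z$, and let $T(G)=\Lambda^q(G^{\mathrm{ab}})$. This functor is polynomial, so the stability hypothesis of Theorem \ref{T:comp} holds by \cite[Theorem G]{RWW17}, applied to its dual. Let $\bar C$ be the normalized bar complex, so that $\bar C_p=\bar P^{\otimes p}$. By the Eilenberg--Zilber theorem, $C_\ast(-\wr\Ss_m)$ is equivalent to $\bar C^{\otimes m}\hq\Ss_m$.

The group $\Hom_\F(\bar P^{\otimes p},T)=\cro_pT(\Z,\dots,\Z)$ vanishes unless $p=q$, in which case it is the sign representation of $\Ss_q$. So $\Hom_\F(\bar C^{\otimes m},T)$ is concentrated in degree $q$. It has a basis indexed by the sequences $(p_1,\dots,p_m)$ of non-negative integers with sum $q$. The Koszul signs cancel the sign representation, and $\Ss_m$ permutes this basis. The orbits are the partitions $\lambda$ of $q$. If $\lambda$ has $m_j(\lambda)$ parts equal to $j$, we obtain, for $n$ large,
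\[H^i\big(\Aut(F_n);\Lambda^q\Z^n\big)\cong\bigoplus_{\lambda\vdash q}H^{i-q}\Big(\Ss_\infty\times\prod_{j\geqslant1}\Ss_{m_j(\lambda)};\Z\Big).\]
Each partition thus contributes one copy of $\Z$ in degree $q$, together with the torsion coming from its symmetries.
\end{example}

\begin{remark}\label{R:quot}
Let $K$ be a non-trivial reductive group in characteristic zero. The quotient of $\OO(K^n)$ by the square of the augmentation ideal is $\kk\oplus(\Z^n\otimes\mathfrak k^\vee)$. By Example \ref{X:ext}, its first stable cohomology group is $\mathfrak k^\vee\neq0$, whereas that of $\OO(K^n)$ vanishes. So the stable cohomology of $\OO_K$ differs from that of its polynomial quotients already in degree one.
\end{remark}

\end{document}
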